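\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\Ev}{{\mathcal E}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{example}{Example}

\begin{document}
\title[Surface groups and products of two trees]{A proper action of surface groups on a product of two locally finite trees}
\author{Claude}
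\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the fundamental group of a closed orientable surface of genus at least two acts freely and properly on a product of two regular trees of finite valence, with quasi-isometrically embedded orbits. This answers a question of Fisher, Larsen, Spatzier and Stover. The two trees are modelled on the real locus of a real Riemann surface and on a pants decomposition perpendicular to it. More generally, every right-angled Coxeter group with bipartite defining graph acts properly on such a product, with an orbit map whose bi-Lipschitz constant is arbitrarily close to $1$.
\end{abstract}
\maketitle

\section{Introduction}

A family of disjoint simple closed geodesics on a closed hyperbolic surface $S$ lifts to a family of disjoint lines in the hyperbolic plane, and $\pi_1(S)$ acts on the tree dual to these lines. If two transverse families cut $S$ into polygons, the action on the product of the two dual trees is free and its orbits are quasi-isometric to the plane. These trees have infinite valence, so the product is not locally compact.

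Fisher, Larsen, Spatzier and Stover \cite{FLSS} asked whether infinite valence can be avoided: does the fundamental group of a closed surface of genus $g\geq2$ act freely and properly on a finite product of trees of \emph{bounded} valence? They found restrictions on such actions, and observed that a faithful representation in $\mathrm{PGL}_2$ over a global field of positive characteristic would provide one. Button \cite{Bu} gave further evidence for a positive answer, and the linear version of the problem is related in \cite{BFML} to a hypothesis of Greenberg and Shalom on commensurators. As far as we know, the question has remained open in every genus and for any number of factors. We show that the answer is yes, that two trees suffice, and that the orbits can be taken undistorted.

Our starting point is the description of real Riemann surfaces by Costa and Parlier \cite{CP}. On such a surface the real locus $\BB$ is perpendicular to a pants decomposition $\PP$, and the two families cut the surface into right-angled hexagons. The involution is recovered by defining a reflection on each piece and noting that these reflections fit together. We use both the configuration and the procedure. The configuration lets us replace $\pi_1(S)$ by the group generated by the reflections in the sides of a hexagon, whose relations only say that perpendicular reflections commute. Each reflection belonging to $\PP$ is then defined on one piece of a locally finite tree, and carried to the other pieces by the reflections belonging to $\BB$. The relations hold whatever the initial choice, so we may choose at random. The resulting tree is a folded copy of the tree dual to $\BB$, and the work lies in showing that a curve must cross $\PP$ many times for each crossing of $\BB$ that is folded away. Exchanging $\BB$ and $\PP$ gives the second tree.

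Theorem \ref{thm:main}, our main result, carries this out for all right-angled Coxeter groups with bipartite defining graph, and Corollary \ref{cor:surface} is the statement for surfaces. The closest earlier results give either an action or local finiteness. Dranishnikov and Januszkiewicz \cite{DJ} embed Coxeter groups equivariantly in products of trees which in general have infinite valence. Quasi-isometric embeddings in products of locally finite trees, which are not equivariant, were found by Dranishnikov and Schroeder \cite{DS} for right-angled Coxeter groups and by Buyalo, Dranishnikov and Schroeder \cite{BDS} for hyperbolic groups. Our random choice is an iterated random covering of graphs in the sense of Amit and Linial \cite{AL}. Words in random automorphisms of a rooted tree are studied in \cite{AV} and \cite{GHSSV}, and the use of a branching process in Lemma \ref{lem:branch} comes from \cite{AV}. The new difficulty here is that half of the generators move the root.

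In Section 4 we describe the two actions of a surface group more precisely and treat some other groups. An example shows that the valence has to grow as the bi-Lipschitz constant of these actions approaches $1$.

\section{Preliminaries}

A \emph{bipartite right-angled Coxeter group} is a group $W$ with finitely many generators $a_i$ and $b_j$, called $a$-letters and $b$-letters, and with relations
\[
a_i^2=b_j^2=1,\qquad a_ib_j=b_ja_i\quad\text{for } j\in J_i,
\]
where the $J_i$ are given sets of indices. A word $u$ is \emph{reduced} if no two consecutive letters are equal, and \emph{geodesic} if it is a shortest word for the element it represents. We write $\bar u$ for $u$ read backwards, $|u|$ for its length, and $|u|_a$, $|u|_b$ for the number of its letters of each kind. The following is Tits' solution of the word problem \cite[Section 3.4]{Da}.

\begin{proposition}\label{prop:tits}
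Any word can be transformed into any geodesic word for the same element of $W$ by exchanging consecutive commuting letters and deleting pairs of consecutive equal letters.
\end{proposition}

For $\gamma\in W$ we may therefore define $|\gamma|$, $|\gamma|_a$ and $|\gamma|_b$ using any geodesic word, and every word for $\gamma$ has at least that many letters of each kind. These numbers do not change if $W$ is enlarged by new generators and by commutation relations involving them. By such an enlargement we can arrange that there are $n$ letters of each kind and that every $J_i$ has even cardinality.

Consider a right-angled hyperbolic hexagon whose sides are labelled $a_1,b_2,a_3,b_1,a_2,b_3$ in cyclic order. By Poincar\'e's polygon theorem, the reflections in its sides generate a bipartite right-angled Coxeter group $W_6$, in which $a_i$ commutes with $b_j$ for $j\ne i$.

\begin{proposition}\label{prop:hexagon}
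For every $g\geq2$, the fundamental group of the closed orientable surface of genus $g$ is isomorphic to a subgroup of finite index in $W_6$.
\end{proposition}

\begin{proof}
The homomorphism $\gamma\mapsto(|\gamma|_a,|\gamma|_b)$ to $(\Z/2)^2$ is injective on the stabilizer of each vertex of the hexagon. Its kernel is thus torsion free, and it preserves orientation. The corresponding surface consists of four hexagons, so it has area $4\pi$ and genus $2$. It has a covering of every genus $g\geq 2$.
\end{proof}

This surface of genus $2$ is made of two pairs of pants pasted without twist. The $a$-sides form the pants decomposition $\PP$ and the $b$-sides form the real locus $\BB$, as in \cite[Theorem 3.2]{CP}.

We now describe the tree. Fix $n$ and sets $J_1,\dots,J_n\subset\{1,\dots,n\}$ of even cardinality. Let $q>n$ be even and put $d=q-1$. The vertices of the $q$-regular tree $T$ are the finite strings of symbols from $\{1,\dots,q\}$ in which consecutive symbols differ. The root $o$ is the empty string, the \emph{level} of a vertex is its length, and its parent is obtained by deleting the last symbol. Every vertex other than $o$ has $d$ children. A descendant has \emph{depth} $t$ if it lies $t$ levels further from the root. A vertex counts as its own descendant and its own ancestor.

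All actions are written on the right. We let $b_j$ delete the first symbol of a string if this symbol is $j$, and put $j$ in front of the string otherwise. This is an involutive automorphism of $T$, which inverts the edge between $o$ and the vertex $j$.

\begin{definition}
Let $T_i$ be the subtree of strings which do not begin with a symbol of $J_i$. A system of partial reflections is a choice, for each $i$, of an involutive automorphism $a_i$ of $T_i$ whose only fixed vertex is $o$.
\end{definition}

\begin{proposition}\label{prop:extend}
Every system of partial reflections extends to an action of $W$ on $T$.
\end{proposition}

\begin{proof}
Every vertex is uniquely of the form $x\beta$, with $x\in T_i$ and $\beta$ in the group generated by the $b_j$ with $j\in J_i$. Put $(x\beta)a_i=(xa_i)\beta$. This is an involutive automorphism of each subtree $T_i\beta$. The remaining edges of $T$ join vertices of the form $o\beta$, and these are fixed. So $a_i$ is an automorphism of $T$, and it commutes with $b_j$ for $j\in J_i$.
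\end{proof}

To a system of partial reflections we associate a labelled graph $G$ with the same vertices as $T$. It has an edge labelled $b_j$ between $x$ and $xb_j$ for all $x$, and an edge labelled $a_i$ between $x$ and $xa_i$ \emph{only for} $x\in T_i$. An $a$-edge lies within one level and a $b$-edge changes the level by one. The only loops are the $a$-edges at $o$. A walk in $G$ is determined by its starting point and the word that labels it, and it is \emph{reduced} if this word is. Its \emph{height} is the largest level it visits.

Let $G^*$ be $G$ with $o$ removed. If an edge of $G^*$ joins $x$ to $x'$, then an edge of $G$ with the same label joins their parents, and edges with the same label match the children of $x$ with those of $x'$. A walk in $G^*$ thus has a \emph{projection}, obtained by replacing each vertex by its parent. It also has a \emph{lift of depth $t$} starting at any given descendant of depth $t$ of its starting point. Projections and lifts have the same label as the original walk. Distinct lifts of the same depth are at distinct vertices at each time.

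An \emph{excursion} is a reduced word of length at least $2$ which labels a closed walk at $o$ that visits $o$ only at its ends. It begins and ends with a $b$-letter, and its height is that of the walk. Every reduced word labelling a closed walk at $o$ is a product of $a$-letters and excursions.

\begin{proposition}\label{prop:decompose}
If a reduced word $u$ labels a walk from $o$ to a vertex of level $m$, then
\[
u=u_0\,\beta_1u_1\,\beta_2u_2\cdots\beta_mu_m,
\]
where each $\beta_r$ is a $b$-letter and each $u_r$ labels a closed walk at $o$. If this closed walk has height $j$, the part of the original walk labelled $u_r$ has height $r+j$.
\end{proposition}

\begin{proof}
Let $\beta_r$ be the step that follows the last visit to level $r-1$. The part labelled $u_r$ starts and ends at level $r$ and visits no smaller level. Project it $r$ times.
\end{proof}

A \emph{cycle} is a closed walk of positive length in $G^*$ which repeats no edge, and no vertex other than its base point. Every reduced closed walk of positive length in $G^*$ contains a cycle. The \emph{girth} of a subgraph is the least length of a cycle in it.

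\begin{proposition}\label{prop:cycles}
{\rm(i)} An excursion or a cycle of height $h$ crosses an $a$-edge of level $h$.

{\rm(ii)} Let $\Gamma\subset G^*$ have at most $\ell$ edges and finite girth $\rho$. A closed walk in $\Gamma$ of positive length less than $2\rho$, whose label is cyclically reduced, is a cycle. There are at most $(3\ell)^4$ such walks.
\end{proposition}

\begin{proof}
At a vertex of level $h$ the walk arrives and leaves by different edges, and at most one edge at this vertex leads to level $h-1$. This proves (i).

If a walk as in (ii) repeated a vertex, it would split into two reduced closed walks, each of length at least $\rho$. To count the walks, cut one of length $L<2\rho$ into at most four pieces of length at most $\lceil L/4\rceil$, and record the first oriented edge of each. The rest of each piece is a reduced walk of length less than $\rho/2$ with known endpoints, so it is uniquely determined. There are at most $(2\ell+1)^4$ records.
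\end{proof}

We choose the partial reflections at random, level by level. On level $1$, each $a_i$ is a uniform perfect matching of the $q-|J_i|$ vertices of $T_i$ on that level. Once the $a_i$ are known up to level $k\geq1$, we attach to each $a$-edge of level $k$ a uniform bijection between the children of its two endpoints. This defines the $a_i$ on level $k+1$. All choices are independent. We denote by $\FF_k$ the $\sigma$-algebra generated by the $a_i$ on the levels at most $k$. It determines all walks of height at most $k$.

\section{Reflections of locally finite trees}

The aim of this section is to show that, for a random system of partial reflections, a reduced closed walk at $o$ has far more $a$-letters than $b$-letters. Throughout, $n$ and the $J_i$ are fixed and $q$ is large. The first two lemmas concern lifts. For a cycle $c$, let $N_t(c)$ be the number of its lifts of depth $t$ which are closed.

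\begin{lemma}\label{lem:branch}
If $c$ is a cycle of height $k$, then $\EE(N_1(c)\mid\FF_k)=1$. Moreover, let $\NN$ be the event that, for every integer $\ell\geq1$, every cycle $c$ of length and height at most $\ell$ satisfies
\[
N_t(c)\leq 2d\ell^2\qquad\text{for all }t\leq\ell .
\]
Then $\Prob(\NN)\to1$ as $q\to\infty$.
\end{lemma}

\begin{proof}
The closed lifts of depth $t$ of $c$ are cycles of height $k+t$, and no two of them share an edge. Going around one of them permutes the children of its base point, and its closed lifts of depth $1$ correspond to the fixed points. By Proposition \ref{prop:cycles}, each of these cycles crosses some $a$-edge of level $k+t$, and it does so only once. Given $\FF_{k+t}$, the permutations are therefore uniform and independent. The number $X$ of fixed points of a uniform permutation has mean $1$, which gives the first statement.

For $z\geq1$ we have $\EE z^X=\sum_{i=0}^d(z-1)^i/i!\leq\exp(z-1)$. Since $\exp(\frac1{r+1})-1\leq\frac1r$ for $r\geq1$, this gives
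\[
\EE\Big(\exp\frac{N_{t+1}(c)}{r+1}\ \Big|\ \FF_{k+t}\Big)\leq\exp\frac{N_t(c)}{r}.
\]
By iteration, $\EE\big(\exp\frac{N_t(c)}{t+1}\mid\FF_k\big)\leq\exp(1)<3$. Fix a vertex, a word and $t\leq \ell$. By Markov's inequality, the probability that the vertex and the word define a cycle with $N_t>2d\ell^2$ is at most $3\exp(-d\ell)$. Hence $\NN$ fails with probability at most
\[
\sum_{\ell\geq1}3(\ell+1)(2nq)^{\ell+1}\exp(-d\ell),
\]
which tends to $0$.
\end{proof}

The next lemma says that the endpoint of a deep lift is hard to predict. This is clear for a walk which crosses some $a$-edge of its top level only once. The point is to allow repetitions.

\begin{lemma}\label{lem:lift}
There is an absolute constant $h_0\geq5$ with the following property. Let $d\geq256$, $h\geq h_0$, $m=\lfloor h/5\rfloor$ and $k=h-m$, and condition on $\FF_k$. Let $\omega$ be a reduced walk in $G^*$, of height $k$ and length at most $h^3$, which crosses an $a$-edge of level $k$. Let $y$ and $y'$ be descendants of depth $m$ of its first and last vertex. Then the probability that $\NN$ holds and that the lift of $\omega$ starting at $y$ ends at $y'$ is at most $d^{-m/2}$.
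\end{lemma}

\begin{proof}
We shall divide the depths $0,\dots,m$ into a small number of intervals, on each of which one fixed coincidence has to persist. Each additional depth in an interval will cost a factor $2/d$.

Put $\ell=h^3$. For $0\leq t\leq m$, let $\omega_t$ be the lift of depth $t$ which starts at an ancestor of $y$. It has height $k+t$. Consider the first step at which $\omega$ crosses an $a$-edge of level $k$. At this step $\omega_t$ crosses an edge $f_t$, from a vertex $x_t$ to a vertex $z_t$.

Call a walk \emph{$t$-free} if it lies in $G^*$, has height at most $k+t$ and does not cross $f_t$. A lift of depth $t-s$ of an $s$-free walk is $t$-free. Let $\pi_t$ be the bijection attached to $f_t$. Let $\HH_t$ be generated by $\FF_{k+t}$ and by the bijections attached to all other $a$-edges of level $k+t$. Then $\HH_t$ determines all lifts of depth $1$ of all $t$-free walks. In particular it determines $x_{t+1}$, because the part of $\omega_t$ before the chosen step is $t$-free. Given $\HH_t$, the bijection $\pi_t$ is uniform. Thus, for $t<m$,
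\begin{equation}\label{eq:uniform}
\text{given $\HH_t$, the vertex $z_{t+1}$ is uniform among the children of $z_t$.}
\end{equation}

For $0\leq s\leq t\leq m$, let $A(s,t)$ be the event that at least one of the following holds. Here a subword means a non-empty block of consecutive letters of the label of $\omega$.

\begin{itemize}
\item[(a)] The walk $\omega_s$ crosses $f_s$ only once, and $\omega_t$ ends at an ancestor of $y'$.

\item[(b)] A subword or reversed subword $v$ labels an $s$-free walk from $z_s$ to $x_s$, and $z_tv=x_t$.

\item[(c)] A subword $v$ labels an $s$-free closed walk at $z_s$, and there are a proper, possibly empty, prefix $v'$ of $v$ and a cycle $c$ based at $z_sv'$ with the following properties. The cycle lies in the graph traced by this closed walk, and is shorter than twice the girth of that graph. Writing $k+s-\Delta$ for its height, we have $N_j(c)\leq2d\ell^2$ for $j=\min(\Delta,t-s)$. The lift of $c$ starting at $z_tv'$ is closed.
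\end{itemize}

In each case the last condition is determined by $\FF_{k+t}$ and all the others by $\FF_{k+s}$. We claim that
\begin{equation}\label{eq:interval}
\Prob\big(A(s,t)\mid\FF_{k+s}\big)\leq d\,\ell^{10}\,(2/d)^{t-s}.
\end{equation}

Consider (a), or (b) with a fixed $v$. If the last condition holds for $t$, then by projection it holds with $t$ replaced by any $r\in[s,t]$. Suppose it holds for $r<t$. Given $\HH_r$, it then holds for $r+1$ for exactly one value of $z_{r+1}$, because the walk that follows $z_r$ is $r$-free. By \eqref{eq:uniform}, the probability is at most $d^{-(t-s)}$.

Now consider (c), with $v$, $v'$ and $c$ fixed and satisfying all conditions but the last. For $s\leq r\leq t$ put $\xi_r=z_rv'$. The walk from $z_r$ to $\xi_r$ is $r$-free. So, for $r<t$ and given $\HH_r$, the vertex $\xi_{r+1}$ is uniform among the children of $\xi_r$. Let $M_r$ be the number of closed lifts of $c$ which have depth $\min(r+\Delta,t)-s$ and start at a descendant of $\xi_r$. These lifts have height at most $k+r$, so they are determined by $\FF_{k+r}$. We have $M_s\leq 2d\ell^2$, and the last condition of (c) says that $M_t=1$. Let us show that
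\begin{equation}\label{eq:martingale}
\EE(M_{r+1}\mid\FF_{k+r})\leq\frac2d\,M_r\qquad(s\leq r<t).
\end{equation}

If $r+\Delta\geq t$, the depth does not change, and each lift counted by $M_r$ is counted by $M_{r+1}$ with probability $1/d$. Suppose that $r+\Delta<t$. Every lift counted by $M_{r+1}$ is then a closed lift of depth $1$ of some cycle $c'$ counted by $M_r$, and $c'$ has height exactly $k+r$. There are two cases.

If $c'$ does not cross $f_r$, its closed lifts of depth $1$ are determined by $\HH_r$. Given $\HH_r$, each of them is counted with probability $1/d$. Their expected number is $1$ by Lemma \ref{lem:branch}, so $c'$ contributes $1/d$.

If $c'$ crosses $f_r$, it does so once. Also $\Delta\geq1$, since for $\Delta=0$ the cycle $c'$ would be a lift of depth $r-s$ of an $s$-free walk. So $c'$ starts at a descendant of a definite child $\xi'$ of $\xi_r$, and its lifts are counted only if $\xi_{r+1}=\xi'$. Given $\HH_r$, this event prescribes one value of $\pi_r$ and has probability $1/d$. The number of closed lifts of depth $1$ of $c'$ is the number of points at which $\pi_r$ agrees with a bijection determined by $\HH_r$. When one value of $\pi_r$ is prescribed, this number has mean at most $1+(d-1)\cdot\frac1{d-1}=2$. So $c'$ contributes at most $2/d$, and \eqref{eq:martingale} is proved.

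It follows that $M_t=1$ with probability at most $2d\ell^2(2/d)^{t-s}$. There are at most $2\ell^2$ choices of $v$ in (b). By Proposition \ref{prop:cycles} there are at most $\ell^3(3\ell)^4$ choices of $(v,v',c)$ in (c). Adding up gives \eqref{eq:interval} as soon as $\ell\geq200$.

Assume now that $\NN$ holds and that $\omega_m$ ends at $y'$. We show that $\{0,\dots,m\}$ can be partitioned into at most
\[
I=(2+\log_{3/2}\ell)\log_2\ell
\]
intervals $[s,t]$, for each of which $A(s,t)$ holds.

Let $P_t$ be the set of steps at which $\omega_t$ crosses $f_t$, and put $\nu_t=|P_t|-1$. The sets $P_t$ decrease with $t$, and all have the same first element. Call a crossing \emph{forward} if it goes from $x_t$ to $z_t$, and \emph{backward} otherwise. This does not depend on $t$, and the first crossing is forward. Partition $\{0,\dots,m\}$ according to the value of $\lfloor\log_{3/2}\nu_t\rfloor$, with a separate class for $\nu_t=0$. This gives at most $2+\log_{3/2}\ell$ intervals. Let $[s,t]$ be one of them. If $\nu_s=0$, then (a) holds.

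Otherwise $\nu_t>\frac23\nu_s$. We claim that there are two consecutive elements of $P_s$ which both belong to $P_t$ and whose directions are not (backward, forward). If not, the second element of $P_s$ is not in $P_t$, and no three consecutive elements of $P_s$ are all in $P_t$. After its first element, $P_s$ then splits into blocks, each made of one element outside $P_t$ followed by at most two elements of $P_t$. This gives $\nu_t\leq\frac23\nu_s$, a contradiction.

Let $v$ be the word between these two steps. It labels an $s$-free part of $\omega_s$. If the two directions agree, then (b) holds for $v$ or for $\bar v$. In the remaining case the directions are (forward, backward). Then $v$ is not empty, because $\omega$ is reduced, and for each $r\in[s,t]$ it labels an $r$-free reduced closed walk at $z_r$. Let $\Gamma_r$ be the graph traced by this walk and $\rho_r$ its girth, so that $2\leq\rho_r\leq\ell$. Projection sends a cycle of $\Gamma_{r+1}$ to a closed walk in $\Gamma_r$ with cyclically reduced label. Hence $\rho_r$ is non-decreasing.

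Subdivide $[s,t]$ according to the value of $\lfloor\log_2\rho_r\rfloor$, into at most $\log_2\ell$ intervals $[s',t']$. A shortest cycle of $\Gamma_{t'}$ is based at $z_{t'}v'$ for some proper prefix $v'$ of $v$. Its projection to $\Gamma_{s'}$ has length less than $2\rho_{s'}$, so it is a cycle $c$ by Proposition \ref{prop:cycles}. The length and height of $c$ are at most $\ell$, so $\NN$ gives the bound on $N_j(c)$. Thus (c) holds for $[s',t']$, and we have the required partition.

There are at most $(m+1)^I$ partitions into at most $I$ intervals. For a fixed partition, the bounds \eqref{eq:interval} multiply, because $A(s,t)$ is determined by $\FF_{k+t}$. The sum of the differences $t-s$ is at least $m-I$. The probability in the statement is therefore at most
\[
\big((m+1)\ell^{10}\big)^I\,d^{2I}\,(2/d)^m .
\]
As $I=O(\log^2h)$, we can choose $h_0$ so that $((m+1)\ell^{10})^I\leq2^m$ and $2I\leq m/4$ for $h\geq h_0$. The bound is then at most $(4d^{-3/4})^m\leq d^{-m/2}$.
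\end{proof}

\begin{lemma}\label{lem:closed}
Let $\eps>0$. With probability tending to $1$ as $q\to\infty$, every reduced word $u$ which labels a closed walk at $o$ satisfies $|u|_b\leq\eps|u|_a$.
\end{lemma}

\begin{proof}
It is enough to consider excursions. Put
\[
\mu=\frac1{12n},\qquad \lambda=\mu^{-1/\eps},\qquad K=6n\lambda,\qquad\theta=\frac1{8K^2}.
\]
These constants do not depend on $q$. For $h\geq0$, give each word the weight
\[
\wt_h(u)=\lambda^{|u|_b}\,\mu^{|u|_a}\exp\frac{|u|}{h+1}.
\]
It is multiplicative in $u$ and decreases with $h$. The weight of a set of words is the sum of their weights. For every $h$, the set of $a$-letters has weight at most $1/4$ and the set of $b$-letters has weight at most $K/2$.

Let $Z_h$ be the $\wt_h$-weight of the set of excursions of height $h$. Let $\Ev_h$ be the event that $Z_j\leq\theta^j$ for $1\leq j\leq h$. If all the $\Ev_h$ hold, every excursion satisfies $\lambda^{|u|_b}\mu^{|u|_a}\leq1$, which is the desired inequality.

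Let $\UU_j$ be the set of all products of $a$-letters and of excursions of height at most $j$, including the empty word. Since $\sum_{i\geq1}\theta^i\leq1/4$, a geometric series gives
\begin{equation}\label{eq:two}
\wt_h(\UU_j)\leq2\qquad\text{on $\Ev_j$, for all $h\geq j$.}
\end{equation}
Enlarge the constant $h_0$ of Lemma \ref{lem:lift} so that $K^2\theta^{-1}\exp(-h_0/2)\leq1/8$.

We first treat the heights $h<h_0$. An excursion of height $h$ is a word of $\UU_{h-1}$ placed between two $b$-letters. If $\Ev_{h-1}$ holds and all excursions have length greater than $L$, then \eqref{eq:two}, used with $\wt_{h-1}$, gives
\[
Z_h\leq K^2\exp\Big(-\frac{L}{h(h+1)}\Big).
\]
Fix $L$, independent of $q$, so that this is at most $\theta^h$ for all $h<h_0$.

With probability tending to $1$ there is no excursion of length at most $L$. Indeed, take a maximal stretch of such an excursion at its top level and project it to level $1$. This gives a non-empty reduced walk within level $1$, of length at most $L$, with both ends in $\{1,\dots,n\}$. The number of possible starting points and labels is bounded independently of $q$. For each of them, reveal the matchings along the walk. As long as every step has reached a new vertex, the next edge has not been revealed, and it leads to $\{1,\dots,n\}$ or to an earlier vertex with probability $O(1/q)$. Hence $\Prob(\Ev_{h_0-1})\to1$.

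Now let $h\geq h_0$, $m=\lfloor h/5\rfloor$ and $k=h-m$, and assume $\Ev_{h-1}$. Given an excursion $u$ of height $h$, consider its first visit to level $h$. Cut it at the last visit to level $m$ before this time, and at the first visit to level $m$ after it. We obtain
\[
u=p\,w\,\overline{p'},
\]
where $p$ and $p'$ label walks from $o$ to level $m$ which do not return to $o$. Projecting the middle part $m$ times shows that $w$ is an excursion of height $k$. By Proposition \ref{prop:decompose}, both $p$ and $p'$ have the form
\begin{equation}\label{eq:form}
\beta_1u_1\cdots\beta_mu_m,\qquad u_r\in\UU_{h-1}.
\end{equation}
By \eqref{eq:two}, the words of this form have total $\wt_h$-weight at most $K^m$. We divide the excursions $u$ into three classes and bound the $\wt_h$-weight of each.

In the first class, one of the $2m$ words $u_r$ has among its factors an excursion of height greater than $2m$. The words of $\UU_{h-1}$ with such a factor have weight at most $4\sum_{j>2m}\theta^j\leq\theta^{2m}$. So this class has weight at most
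\[
mK^{2m}\theta^{2m}\theta^k=m\,8^{-m}\theta^h\leq\theta^h/8 .
\]

In the second class, $|w|>h^3$. Since $\frac1{k+1}-\frac1{h+1}\geq\frac m{2h^2}$, we have $\wt_h(w)\leq\exp(-mh/2)\wt_k(w)$. So this class has weight at most
\[
K^{2m}\exp(-mh/2)\,\theta^k=\big(K^2\theta^{-1}\exp(-h/2)\big)^m\theta^h\leq\theta^h/8 .
\]

The third class consists of the remaining excursions. Let $Y_h$ be its weight. Call a triple $(p,w,p')$ \emph{admissible} if $w$ is an excursion of height $k$ and length at most $h^3$, and if $p$ and $p'$ have the form \eqref{eq:form} with all $u_r\in\UU_{2m}$ and label walks of height at most $3m$ from $o$ to level $m$. Every excursion of the third class gives an admissible triple. Since $3m\leq k$, the set of admissible triples and the vertices $op$, $op'$ are determined by $\FF_k$. On $\Ev_k$, these triples have total weight at most $K^{2m}\theta^k$.

Fix an admissible triple and write $w=b_jw^\circ b_{j'}$. The word $w^\circ$ labels a reduced walk $\omega$ in $G^*$ from the vertex $j$ to the vertex $j'$. This walk crosses an $a$-edge of level $k$ by Proposition \ref{prop:cycles}. If the triple comes from an excursion $u$, then $y=opb_j$ and $y'=op'b_{j'}$ are descendants of depth $m$ of $j$ and $j'$, and the lift of $\omega$ starting at $y$ ends at $y'$. Lemma \ref{lem:lift} therefore gives
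\[
\EE\big(Y_h\mathbf 1_{\NN\cap\Ev_k}\big)\leq K^{2m}\theta^kd^{-m/2}.
\]

If $\Ev_{h-1}$ holds and $\Ev_h$ fails, then $Y_h>\theta^h/2$. By Markov's inequality,
\[
\Prob\big((\NN\cap\Ev_{h-1})\setminus\Ev_h\big)\leq2\big(8K^4d^{-1/2}\big)^{\lfloor h/5\rfloor}.
\]
The sum of these bounds over $h\geq h_0$ tends to $0$ as $q\to\infty$. As $\NN$ and $\Ev_{h_0-1}$ have probability tending to $1$, so does the intersection of all the $\Ev_h$.
\end{proof}

We now have everything needed for the theorem.

\begin{theorem}\label{thm:main}
Let $W$ be a bipartite right-angled Coxeter group and let $0<\eps<1$. For every sufficiently large even $q$, there are two actions of $W$ on the $q$-regular tree $T$ such that the distances $D_1(\gamma)$ and $D_2(\gamma)$ by which $\gamma$ moves the root satisfy
\begin{equation}\label{eq:main}
|\gamma|_b-\eps|\gamma|_a\leq D_1(\gamma)\leq|\gamma|_b,\qquad
|\gamma|_a-\eps|\gamma|_b\leq D_2(\gamma)\leq|\gamma|_a
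\end{equation}
for all $\gamma\in W$. In particular
\[
(1-\eps)|\gamma|\leq D_1(\gamma)+D_2(\gamma)\leq|\gamma|,
\]
and the diagonal action on $T\times T$ is proper.
\end{theorem}

\begin{proof}
By symmetry it suffices to construct the first action. After enlarging $W$, we may assume that there are $n$ letters of each kind and that the $J_i$ have even cardinality. Choose a system of partial reflections satisfying the conclusion of Lemma \ref{lem:closed}, and extend it by Proposition \ref{prop:extend}. The $a$-letters fix $o$ and the $b$-letters move it by $1$, so $D_1(\gamma)\leq|\gamma|_b$.

Take a geodesic word for $\gamma$ and apply its letters successively to $o$. Suppose that a letter $a_i$ is applied at a vertex $x\beta$, where $x\in T_i$ and $\beta$ is a word in the $b_j$ with $j\in J_i$. Replace this letter by $\bar\beta a_i\beta$. This does not change the element of $W$. After all these replacements, the word labels a walk in $G$ from $o$ to $o\gamma$. Deleting pairs of consecutive equal letters, we obtain a reduced word $u$ which still represents $\gamma$ and labels such a walk. No $a$-letter has been added, so $|u|_a\leq|\gamma|_a$. By Proposition \ref{prop:tits}, $|u|_b\geq|\gamma|_b$.

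The walk ends at level $D_1(\gamma)$. Decompose $u$ as in Proposition \ref{prop:decompose} and apply Lemma \ref{lem:closed} to each $u_r$. We get
\[
|\gamma|_b\leq|u|_b\leq D_1(\gamma)+\eps|u|_a\leq D_1(\gamma)+\eps|\gamma|_a .
\]
This proves \eqref{eq:main}. Adding the two inequalities shows that only finitely many elements move $(o,o)$ by less than any given distance, so the action is proper.
\end{proof}

The answer to the question of \cite{FLSS} follows.

\begin{corollary}\label{cor:surface}
There is an integer $q$ such that, for every closed orientable surface $S$ of genus $g\geq2$, the group $\pi_1(S)$ acts freely and properly on the product of two $q$-regular trees. The action preserves the factors, and its orbit maps are quasi-isometric embeddings.
\end{corollary}

\begin{proof}
Apply the theorem to $W_6$ and restrict to the subgroup given by Proposition \ref{prop:hexagon}. This subgroup has finite index, so it is quasi-isometric to $W_6$. Its point stabilizers are finite, and hence trivial because it is torsion free.
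\end{proof}

\begin{remark}
Two factors are needed, since a torsion free group acting properly on one tree is free.
\end{remark}

\section{Further consequences of the construction}

The inequalities \eqref{eq:main} show how closely the two trees follow the real locus and the pants decomposition. Let $\pi_1(S)\subset W_6$ be as in Proposition \ref{prop:hexagon}, and denote again by $\BB$ and $\PP$ the preimages in $S$ of the two families. We write $i(\cdot,\cdot)$ for the geometric intersection number. A subgroup is \emph{commensurated} if its intersection with each of its conjugates has finite index in it.

\begin{proposition}
For the actions of Theorem \ref{thm:main}, the translation length $\tau_1(\gamma)$ of $\gamma\in\pi_1(S)$ on the first tree satisfies
\[
i(\gamma,\BB)-\eps\, i(\gamma,\PP)\leq\tau_1(\gamma)\leq i(\gamma,\BB).
\]
The same holds on the second tree with $\BB$ and $\PP$ exchanged. Each of the two actions of $\pi_1(S)$ is faithful. The two stabilizers of the root are infinite commensurated subgroups of $\pi_1(S)$ with trivial intersection.
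\end{proposition}

\begin{proof}
The number $|\gamma|_b$ counts the lifts of $\BB$ which separate the hexagon from its image under $\gamma$. So $|\gamma^r|_b/r\to i(\gamma,\BB)$, and likewise $|\gamma^r|_a/r\to i(\gamma,\PP)$. Since $D_1(\gamma^r)/r\to\tau_1(\gamma)$, the inequalities follow from \eqref{eq:main}.

Suppose that $\gamma\in\pi_1(S)$ acts trivially on the first tree, and let $\beta$ be $b_1b_2$ or $b_1b_3$. The conjugates $\gamma_r=\beta^r\gamma\beta^{-r}$ also act trivially, and $|\gamma_r|_a\leq|\gamma|_a$. By \eqref{eq:main} their lengths are bounded, so $\gamma$ commutes with a non-zero power of $\beta$. The two choices of $\beta$ are translations of the hyperbolic plane with different axes. Hence $\gamma=1$. The second tree is treated in the same way.

The first stabilizer contains a subgroup of finite index of the infinite group $\langle a_1,a_2,a_3\rangle$, and the second contains one of $\langle b_1,b_2,b_3\rangle$. Vertex stabilizers in a locally finite tree are commensurated. The intersection is trivial because the diagonal action is free.
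\end{proof}

In particular, $\pi_1(S)$ is a discrete subgroup of $\mathrm{Aut}(T)\times\mathrm{Aut}(T)$ whose two projections are injective and not discrete.

The theorem also applies to groups other than surface groups. A square complex is called $\mathcal{VH}$ if its edges are divided into two classes which alternate around every square.

\begin{proposition}
The following groups act freely and properly on a product of two regular trees of finite valence, with quasi-isometrically embedded orbits:
\begin{itemize}
\item[(i)] every right-angled Artin group defined by a finite bipartite graph;
\item[(ii)] a subgroup of finite index in $\pi_1(X)$, whenever $X$ is a compact non-positively curved $\mathcal{VH}$ square complex and $\pi_1(X)$ is hyperbolic.
\end{itemize}
\end{proposition}

\begin{proof}
For (i), replace each Artin generator $v$ by two involutions $v'$ and $v''$ which do not commute. Let both commute with $w'$ and $w''$ whenever $v$ and $w$ are adjacent. This defines a bipartite right-angled Coxeter group, and $v\mapsto v'v''$ defines a homomorphism to it. By Proposition \ref{prop:tits}, the image of a word fails to be geodesic only if it has two equal letters separated by letters that commute with them. These come from some $v$ and $v^{-1}$ separated by letters that commute with $v$. So the homomorphism sends geodesic words to geodesic words, and Theorem \ref{thm:main} applies.

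For (ii), Agol \cite{Ag} proved that a compact non-positively curved cube complex with hyperbolic fundamental group is virtually special. By Haglund and Wise \cite{HW}, some finite cover of $X$ then admits a local isometry to the Salvetti complex of the right-angled Artin group defined by the crossing graph of its hyperplanes. Its fundamental group is thus an undistorted subgroup of that Artin group. Two hyperplanes that cross are dual to edges of different classes, so the graph is bipartite and (i) applies.
\end{proof}

\begin{example}
The loss $\eps$ in \eqref{eq:main} cannot be removed. Take $W=W_6$ and $r=\lfloor\log_2q\rfloor+2$. There are $2^{r-1}>q$ reduced words of length $r$ in the $a$-letters which begin with $a_1$. In the first action they fix the root, so two of them, say $\alpha$ and $\alpha'$, send $ob_1$ to the same vertex. Then $\gamma=b_1\alpha\overline{\alpha'}b_1$ fixes the root. After cancellation, $\alpha\overline{\alpha'}$ still begins with $a_1$, which does not commute with $b_1$. Hence $|\gamma|_b=2$ and $|\gamma|_a\leq2r$, and \eqref{eq:main} forces
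\[
\eps\geq\frac1{\log_2q+2}.
\]
\end{example}

The actions sought in \cite{FLSS} by arithmetic methods come from linear representations over local fields. Ours use the full automorphism group of the tree, and the proof depends on having independent choices at every level. They therefore do not decide whether a surface group embeds discretely in a product of groups $\mathrm{PGL}_2$ over non-archimedean local fields. The bipartite hypothesis is what allows the partial reflections to be chosen independently of one another. We do not know whether every right-angled Coxeter group acts properly on a finite product of locally finite trees.

\begin{thebibliography}{99}

\bibitem{AV} M. Ab\'ert and B. Vir\'ag, \emph{Dimension and randomness in groups acting on rooted trees}, J. Amer. Math. Soc. 18 (2005), 157--192.

\bibitem{Ag} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013), 1045--1087.

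\bibitem{AL} A. Amit and N. Linial, \emph{Random graph coverings I: general theory and graph connectivity}, Combinatorica 22 (2002), 1--18.

\bibitem{BFML} N. Brody, D. Fisher, M. Mj and W. van Limbeek, \emph{Greenberg--Shalom's commensurator hypothesis and applications}, arXiv preprint, 2023.

\bibitem{Bu} J. O. Button, \emph{Groups acting faithfully on trees and properly on products of trees}, ar\-Xiv preprint, 2019.

\bibitem{BDS} S. Buyalo, A. Dranishnikov and V. Schroeder, \emph{Embedding of hyperbolic groups into products of binary trees}, Invent. Math. 169 (2007), 153--192.

\bibitem{CP} A. F. Costa and H. Parlier, \emph{A geometric characterization of orientation reversing involutions}, J. Lond. Math. Soc. (2) 77 (2008), 287--298.

\bibitem{Da} M. W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem{DJ} A. Dranishnikov and T. Januszkiewicz, \emph{Every Coxeter group acts amenably on a compact space}, Topology Proc. 24 (1999), 135--141.

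\bibitem{DS} A. Dranishnikov and V. Schroeder, \emph{Embedding of Coxeter groups in a product of trees}, arXiv preprint, 2004.

\bibitem{FLSS} D. Fisher, M. Larsen, R. Spatzier and M. Stover, \emph{Character varieties and actions on products of trees}, Israel J. Math. 225 (2018), 889--907.

\bibitem{GHSSV} A. Gamburd, S. Hoory, M. Shahshahani, A. Shalev and B. Vir\'ag, \emph{On the girth of random Cayley graphs}, Random Structures Algorithms 35 (2009), 100--117.

\bibitem{HW} F. Haglund and D. T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008), 1551--1620.

\end{thebibliography}

\end{document}
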